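\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\al}{\alpha}
\newcommand{\s}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\bq}{\bar q}
\newcommand{\noi}{\noindent}

\begin{document}

\title[Unconditional uniqueness for NLS on $\R^d$]
{Unconditional uniqueness for nonlinear Schr\"odinger equations on $\R^d$ in the full range of regularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

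\begin{abstract}
We answer the question of unconditional uniqueness, which goes back to Kato (1995), for nonlinear Schr\"odinger equations (NLS) on $\R^d$ with a nonlinearity of growth $|u|^{\al+1}$. Suppose that $s\ge0$, that $s$ is at least the scaling-critical regularity, and that $H^s(\R^d)\subset L^{\al+1}_{\rm loc}(\R^d)$. We prove that solutions are unique in $C([0,T];H^s(\R^d))$ unless $(d,\al,s)=(4,1,0)$. In that one case, uniqueness fails for the focusing equation. The result includes the mass-critical NLS in $L^2(\R^d)$, $d\ge5$, without symmetry. For the defocusing mass-critical NLS in these dimensions, we further show that every distributional solution in $L^\infty_tL^2_x$ is the global scattering solution. The main tool is a modulation estimate for functions of finite mass, valid in a range where the inhomogeneous Strichartz estimates are false.
\end{abstract}

\maketitle
\tableofcontents

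\section{Introduction}

\subsection{Main results}
This paper is about uniqueness for the nonlinear Schr\"odinger equation (NLS):
\begin{equation}\label{NLS}
\begin{cases}
i\dt u+\Delta u=\N(u)\\
u|_{t=0}=u_0\in H^s(\R^d),
\end{cases}
\qquad (x,t)\in\R^d\times[0,T].
\end{equation}
Here $\N:\C\to\C$ is any function such that, for some $\al>0$,
\begin{equation}\label{N1}
\N(0)=0,\qquad |\N(z_1)-\N(z_2)|\le C_0(1+|z_1|+|z_2|)^\al|z_1-z_2|.
\end{equation}
The main examples are the defocusing power $\N(u)=|u|^\al u$ and the focusing power $\N(u)=-|u|^\al u$. By a \emph{solution} we mean a function $u\in L^\infty([0,T];L^2)$, with $\N(u)\in L^\infty([0,T];L^1+L^2)$, which satisfies the equation in the sense of distributions. Such a function is weakly continuous in $L^2$, so the initial condition makes sense.

The usual well-posedness theory \cite{CW,Caz} gives uniqueness only among solutions that lie in a Strichartz space. Following Kato \cite{Kato}, one speaks of \emph{unconditional} uniqueness when it holds in all of $C([0,T];H^s)$. The natural range for this question is
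\begin{equation}\label{range}
s\ge\max\Big(0,\ \frac d2-\frac2\al,\ \frac d2-\frac d{\al+1}\Big).
\end{equation}
The first two thresholds come from the Galilean and scaling symmetries. Below the third one, $|u|^{\al+1}$ need not be locally integrable.

We recall what is known in this range. Kato \cite{Kato} proved unconditional uniqueness when $d=1$, when $s\ge\frac d2$, and when $d\ge2$ and
\[
\al<\frac{\min(4,\,2+2s)}{d-2s}.
\]
The scaling-critical cases with $s\ge1$ follow from the endpoint Strichartz estimate; see \cite{Caz}. For $s<1$, the range was enlarged by Furioli-Terraneo \cite{FT}, Rogers \cite{Rog}, Win-Tsutsumi \cite{WT}, and Han-Fang \cite{HF}. These works use spaces of negative regularity and, in part, the non-admissible Strichartz estimates of Foschi \cite{Fos} and Vilela \cite{Vil}. Tao \cite{Tao} treated the focusing mass-critical equation ($\al=\frac4d$, $s=0$) for \emph{radial} solutions in dimensions $d\ge5$. Recently, Luo-Zheng \cite{LZ1} settled the cubic equation in $\dot H^{\frac12}(\R^3)$.

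A different method is based on normal form reductions. It was developed by Guo-Kwon-Oh \cite{GKO} and Kishimoto \cite{Kis} on tori, and by Kwon-Oh-Yoon \cite{KOY} on the line, where it reaches the threshold $s=\frac16$ of \eqref{range} for the cubic NLS. The authors of \cite{KOY} point to equations on $\R^d$ as a further field of application.

To the best of our knowledge, for every $d\ge3$ these results leave open a part of \eqref{range} with non-empty interior, in which $s$ is small and $\al$ is close to its largest allowed value. The open cases include the quadratic NLS in $L^2(\R^3)$ and the non-radial mass-critical NLS. Our main theorem covers all of \eqref{range} except for one point.

\begin{theorem}\label{THM:1}
Let $d\ge1$, let $\N$ satisfy \eqref{N1}, and let $s$ satisfy \eqref{range}. Suppose that $(d,\al,s)\ne(4,1,0)$. Then any two solutions to \eqref{NLS} in $C([0,T];H^s(\R^d))$ with the same initial data coincide.
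\end{theorem}

The exception cannot be removed.

\begin{theorem}\label{THM:2}
Let $d=4$ and $\N(u)=-|u|u$. There are initial data $u_0$, of arbitrarily small $L^2$-norm, for which \eqref{NLS} has two mass-conserving solutions in $C(\R;L^2(\R^4))$ that do not coincide on any interval $[0,T]$, $T>0$.
\end{theorem}

Apart from the case $(d,\al,s)=(3,2,\frac12)$, the proof of Theorem \ref{THM:1} uses no differentiability. Condition \eqref{range} says exactly that $H^s\subset L^2\cap L^{r_*}$, where
\[
r_*=\max\Big(2,\ \frac{d\al}2,\ \al+1\Big),
\]
and uniqueness already holds in this Lebesgue space.

\begin{theorem}\label{THM:3}
Let $d\ge1$, let $\N$ satisfy \eqref{N1}, and let $r_*\le r<\infty$. Let $u_1,u_2\in L^\infty([0,T];L^2\cap L^r)$ be solutions to \eqref{NLS} with the same initial data. Suppose that either
\begin{itemize}
\item[\textup{(i)}] $r>\frac{d\al}2$, or
\item[\textup{(ii)}] $r=\frac{d\al}2>\al+1$ and $u_1,u_2\in C([0,T];L^r)$.
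\end{itemize}
Then $u_1=u_2$.
\end{theorem}

The only exponents left out are the doubly critical ones, $r=\frac{d\al}2=\al+1\ge2$. These are $(d,\al,r)=(3,2,3)$ and $(4,1,2)$.

For the mass-critical equation, continuity in time can be dropped as well. Let $Q$ be the ground state, that is, the positive radial $H^1$-solution to $\Delta Q-Q+Q^{1+\frac4d}=0$.

\begin{theorem}\label{THM:4}
Let $d\ge5$ and $\N(u)=\pm|u|^{\frac4d}u$. Let $u\in L^\infty([0,T];L^2(\R^d))$ be a distributional solution to \eqref{NLS}. In the focusing case, assume that $\|u\|_{L^\infty_tL^2_x}<\|Q\|_{L^2}$. Then
\[
u\in C([0,T];L^2)\cap L^{\frac{2(d+2)}d}(\R^d\times[0,T]).
\]
In particular, $u$ conserves mass and is the restriction of the unique global scattering solution with data $u_0$.
\end{theorem}

No mass inequality is assumed here, and $u$ is not assumed to be a limit of smooth solutions. The restriction in the focusing case is sharp. Indeed, the pseudoconformal blowup solution, continued by zero after the blowup time, is a distributional solution with $\|u\|_{L^\infty_tL^2_x}=\|Q\|_{L^2}$; see \cite{Tao}.

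\subsection{Modulation approach}
We describe the argument for the mass-critical equation. The difference $w$ of two solutions satisfies $(i\dt+\Delta)w=F$ with $|F|\le V|w|$. Up to a bounded part, $V$ is small in $L^\infty_tL^{d/2}_x$. Since $w$ is only in $L^2_x$, we only know that $F\in L^p_x$ with $p=\frac{2d}{d+4}$. One would like to use
\[
\bigg\|\int_0^te^{i(t-t')\Delta}F(t')dt'\bigg\|_{L^2([0,1];L^2)}\les\|F\|_{L^2([0,1];L^p)}.
\]
This is false for every $p<\frac{2d}{d+2}$. For $F$ supported in $t\le\frac12$, it is dual to a homogeneous Strichartz estimate that scaling rules out. In other words, a general source in $L^p_x$ radiates an infinite amount of mass.

Our source is not general, because $w$ is known to have finite mass. Let $v(t)=e^{-it\Delta}w(t)$ be the interaction representation, extended by constants outside $[0,T]$. We use the identity
\begin{equation}\label{ID}
\begin{split}
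\int_\R\|v(t+h)-v(t)\|_{L^2}^2dt
&=h\|v(T)-v(0)\|_{L^2}^2\\
&\quad-\int_0^T\!\!\int_0^T\min(h,|t-t'|)\big\langle e^{i(t-t')\Delta}F(t'),F(t)\big\rangle dt'dt.
\end{split}
\end{equation}
The radiated mass appears only in the first term on the right, which is finite by assumption. In the second term, the weight vanishes on the diagonal and removes one power from the singularity of the dispersive estimate. This gain lowers the usable exponent from $\frac{2d}{d+2}$ to $\frac{2d}{d+4}$.

The left-hand side of \eqref{ID} measures the part of $w$ with modulation at least $h^{-1}$. The part with lower modulation obeys Strichartz estimates on time intervals of length $h$. These two facts give a closed system of inequalities for the sizes of the dyadic modulation pieces of $w$. Solving it puts $w$ in a space close to the endpoint Strichartz space, where a contraction argument applies.

\subsection{Remarks \& comments}
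The use of the interaction representation, with a splitting according to the size of the modulation, follows the normal form method \cite{GKO,KOY}. We do not expand the nonlinearity, so it need not be a polynomial.

The identity \eqref{ID} is a form of the double Duhamel argument of Colliander-Keel-Staffilani-Takaoka-Tao \cite{CKSTT}. Its stationary counterpart is Goldberg's $L^2$-estimate \cite{Gol} for the Helmholtz equation with an $L^p$-source whose Fourier transform vanishes on the sphere. Lemma \ref{LEM:bi} adapts the bilinear argument of Keel-Tao \cite{KT}, and Corollary \ref{COR:FV} is a case of the estimates in \cite{Fos,Vil}.

The closest recent works are those of Luo-Zheng on the three-dimensional cubic equation. They use a double Duhamel iteration on $\R^3$ \cite{LZ1} and a high-low modulation decomposition on $\mathbb T^3$ \cite{LZ2}. For the pure power, the case $(d,\al,s)=(3,2,\frac12)$ of Theorem \ref{THM:1} is their result. We include a short proof of this case for all nonlinearities \eqref{N1}. Its intermediate goal, $u\in L^2_tL^6_x$, is taken from \cite{LZ2}.

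Theorem \ref{THM:3} parallels the uniqueness theorem of Brezis-Cazenave \cite{BC} for the semilinear heat equation. For that equation, Ni-Sacks \cite{NS} used singular stationary solutions to prove non-uniqueness in the doubly critical case. Theorem \ref{THM:2} uses the same mechanism.

Section \ref{SEC:2} contains the modulation estimates. In Section \ref{SEC:3}, we apply them to linear equations with rough time-dependent potentials. The four theorems are proved in Section \ref{SEC:4}.

\medskip\noi
{\bf Notations.}
We write $A\les B$ if $A\le CB$ for a constant $C$, and $A\sim B$ if also $B\les A$. The bracket $\langle\cdot,\cdot\rangle$ is the inner product of $L^2(\R^d)$, and $p'$ is the exponent dual to $p$. We set $L^a_TL^p=L^a([0,T];L^p(\R^d))$ and
\[
L=i\dt+\Delta,\qquad S(t)=e^{it\Delta},\qquad \D F(t)=-i\int_0^tS(t-t')F(t')dt'.
\]
Uniqueness and regularity are local in time, so we assume from now on that $0<T\le1$.

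\section{Modulation estimates}\label{SEC:2}

\subsection{Dispersive and bilinear estimates}
Fix a real number $\s$ with
\begin{equation}\label{sig}
\s>1\qquad\text{and}\qquad \s\ge\tfrac d2.
\end{equation}
The main case is $\s=\frac d2$. Larger values let us treat subcritical problems, including $d=1,2$, at the same time. The dispersive estimate implies
\begin{equation}\label{disp}
\|S(t)f\|_{L^{p'}}\le|t|^{-\s(\frac2p-1)}\|f\|_{L^p},\qquad 0<|t|\le1,\quad 1\le p\le2.
\end{equation}
For $0\le b\le\frac12$, define $p_b$ and $q_b$ by
\begin{equation}\label{exp}
\frac1{p_b}=\frac12+\frac{1-b}\s,\qquad \frac1{q_b}=\frac12-\frac b\s,
\qquad\text{so that}\qquad \frac1{p_b}=\frac1{q_b}+\frac1\s.
\end{equation}
We write $\bq=q_{1/2}=\frac{2\s}{\s-1}$. Then $p_{1/2}=\bq'$.

By \eqref{disp}, the theorem of Keel-Tao \cite[Theorem 1.2]{KT} applies to $\ind_{[0,1]}(t)S(t)$ with decay exponent $\s$. It gives the following Strichartz estimate. Let $J=[t_0,t_1]$ have length at most one, and let $z$ be the solution to $Lz=F+G$ on $J$ given by the Duhamel formula. Then
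\begin{equation}\label{Str}
\|z\|_{C(J;L^2)}+\|z\|_{L^2(J;L^{\bq})}
\les\|z(t_0)\|_{L^2}+\|F\|_{L^2(J;L^{\bq'})}+\|G\|_{L^1(J;L^2)}.
\end{equation}
In particular, \eqref{Str} controls sources in the space
\[
Y(J)=L^2(J;L^{\bq'})+L^2(J;L^2).
\]
We set $Y_T=Y([0,T])$.

\begin{lemma}\label{LEM:bi}
Let $\nu\in\{0,1\}$, $\s>1+\nu$, and $0\le\eta<\delta:=\frac{\s-1-\nu}{4\s-2}$. Set $m=\frac{1+\nu}2$ and define $p,\tilde p\in(1,2)$ by
\[
\frac1p=\frac12+\frac{m+\eta}\s,\qquad \frac1{\tilde p}=\frac12+\frac{m-\eta}\s.
\]
Let $\theta$ be a measurable function with $|\theta(\tau)|\le|\tau|^\nu$. Then, for $F,G\in L^2_TL^2$,
\begin{equation}\label{bi}
\bigg|\int_0^T\!\!\int_0^T\theta(t-t')\langle S(-t')F(t'),S(-t)G(t)\rangle dt'dt\bigg|
\les\|F\|_{L^2_TL^p}\|G\|_{L^2_TL^{\tilde p}},
\end{equation}
with a constant independent of $\theta$ and $T$.
\end{lemma}

\begin{proof}
For $\lambda\in2^\Z$, let $B_\lambda(F,G)$ be the part of the integral where $\frac\lambda2<|t-t'|\le\lambda$. By \eqref{disp} and Young's inequality,
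\begin{equation}\label{B1}
|B_\lambda(F,G)|\les\lambda^{2m-\s}\|F\|_{L^2_TL^1}\|G\|_{L^2_TL^1}.
\end{equation}
For fixed $t$, \eqref{Str} bounds the $L^2$-norm of the $t'$-integral of $\theta(t-t')S(-t')F(t')$ over this region by $C\lambda^\nu\|F\|_{L^2([t-\lambda,t+\lambda]\cap[0,T];L^{\bq'})}$. The Cauchy-Schwarz inequality in $t$ then gives
\begin{equation}\label{B2}
|B_\lambda(F,G)|\les\lambda^{2m-\frac12}\|F\|_{L^2_TL^{\bq'}}\|G\|_{L^2_TL^2}.
\end{equation}
The same bound holds with the roles of $F$ and $G$ exchanged.

Let $F^*(t,\cdot)$ be the decreasing rearrangement of $|F(t)|$. Write $F=\sum_{k\in\Z}F_k$, where $F_k(t)$ is the restriction of $F(t)$ to the set
\[
\big\{x:\ F^*(t,2^{k+1})<|F(x,t)|\le F^*(t,2^k)\big\}.
\]
This set has measure at most $2^{k+1}$, and the series converges in $L^2_TL^2$. Put $f_k=\|2^{k/p}F^*(t,2^k)\|_{L^2_t}$ and $\tau_k=2^{k/\s}$. We have $\sum_k2^kF^*(t,2^k)^p\les\|F(t)\|_{L^p}^p$ and $\ell^p\subset\ell^2$. Hence
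\[
\sum_kf_k^2\les\|F\|_{L^2_TL^p}^2,\qquad
\|F_k\|_{L^2_TL^a}\les\tau_k^{\s(\frac1a-\frac12)-m-\eta}f_k\quad(1\le a\le2).
\]
Decompose $G=\sum_\ell G_\ell$ in the same way. We obtain numbers $g_\ell$ with
\[
\sum_\ell g_\ell^2\les\|G\|_{L^2_TL^{\tilde p}}^2,\qquad
\|G_\ell\|_{L^2_TL^a}\les\tau_\ell^{\s(\frac1a-\frac12)-m+\eta}g_\ell\quad(1\le a\le2).
\]

Set $y=\lambda(\tau_k\tau_\ell)^{-1/2}$ and $\rho=2^{-|k-\ell|/\s}$. We apply \eqref{B1} and \eqref{B2} to $F_k$ and $G_\ell$. In \eqref{B2}, we place the piece with the smaller index in $L^{\bq'}$. Since $\s(\frac1{\bq'}-\frac12)=\frac12$, this yields
\[
|B_\lambda(F_k,G_\ell)|\les\rho^{-\eta}\min\big(y^{-(\s-2m)},\ \rho^{\frac14}y^{2m-\frac12}\big)f_kg_\ell.
\]
The two terms in the minimum agree when $y^{\s-1/2}=\rho^{-1/4}$, and their common value is then $\rho^\delta$. Summing two geometric series, we find
\[
\sum_{\lambda}|B_\lambda(F_k,G_\ell)|\les2^{-\frac{\delta-\eta}\s|k-\ell|}f_kg_\ell.
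\]
Young's inequality for sequences now gives \eqref{bi}.
\end{proof}

\begin{corollary}\label{COR:FV}
Let $\frac12-\frac{\s-1}{4\s-2}<b\le\frac12$. Then $\|\D F\|_{L^2_TL^{q_b}}\les\|F\|_{L^2_TL^{p_b}}$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{LEM:bi} with $\nu=0$, $\theta=\ind_{(0,\infty)}$, and $\eta=\frac12-b$. Then $p=p_b$ and $\tilde p=q_b'$, and the claim follows by duality and density.
\end{proof}

\subsection{Modulation estimates for functions of finite mass}
Let $w\in L^\infty_TL^2$ and $F\in L^1_T(L^1+L^2)$ satisfy $Lw=F$ in the sense of distributions. Then $\dt w\in L^1_TH^{-d-2}$, so $w$ has a representative that is continuous in $H^{-d-2}$. We always use this representative. It is weakly continuous in $L^2$, and for every $t\in[0,T]$ it satisfies
\[
\|w(t)\|_{L^2}\le\|w\|_{L^\infty_TL^2},\qquad w(t)=S(t)w(0)+\D F(t).
\]
Let $v(t)=S(-t)w(t)$. We extend $v$ by $v(0)$ for $t<0$ and by $v(T)$ for $t>T$, and we extend $F$ by zero. For $0<h\le1$, define
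\[
\Omega_w(h)=\sup_{0<\tau\le h}\|v(\cdot+\tau)-v\|_{L^2(\R;L^2)}.
\]
This is a seminorm in $w$. It is non-decreasing in $h$ and tends to $0$ as $h\to0$.

\begin{proposition}[Modulation estimate]\label{PROP:mod}
Let $0\le b<\frac12$ with $p_b\ge1$. If $b=0$, assume that $p_0>1$. Let $w\in L^\infty_TL^2$ satisfy $Lw=F^\sharp+F^\flat$, where $F^\sharp\in L^2_TL^{p_b}$ and $F^\flat\in Y_T$. Then, for $0<h\le1$,
\begin{equation}\label{mod}
\Omega_w(h)\les h^{\frac12}\big(\|w\|_{L^\infty_TL^2}+\|F^\flat\|_{Y_T}\big)+h^b\|F^\sharp\|_{L^2_TL^{p_b}}.
\end{equation}
\end{proposition}

\begin{proof}
We first remove $F^\flat$. Write $F^\flat=F_1+F_2$ with $F_1\in L^2_TL^{\bq'}$ and $F_2\in L^2_TL^2$. By \eqref{Str},
\[
\bigg\|\int_t^{t+\tau}S(-t')F^\flat(t')dt'\bigg\|_{L^2}^2
\les\int_t^{t+\tau}\Big(\|F_1(t')\|_{L^{\bq'}}^2+\|F_2(t')\|_{L^2}^2\Big)dt'.
\]
Integration in $t$ gives $\Omega_{\D F^\flat}(h)\les h^{1/2}\|F^\flat\|_{Y_T}$. We also have $\|\D F^\flat\|_{L^\infty_TL^2}\les\|F^\flat\|_{Y_T}$. Replacing $w$ by $w-\D F^\flat$, we may thus assume that $F^\flat=0$.

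Next, convolve $w$ and $F^\sharp$ in $x$ with a non-negative smooth approximate identity. This preserves the equation and does not increase the right-hand side of \eqref{mod}. By Fatou's lemma, it is enough to prove \eqref{mod} for the regularized functions. We may therefore assume that $F^\sharp\in L^2_TL^2$.

Set $H(t,t')=\langle S(-t')F^\sharp(t'),S(-t)F^\sharp(t)\rangle$, which is integrable on $\R^2$. For $t_1<t_2$, the Duhamel formula gives
\[
\|v(t_2)-v(t_1)\|_{L^2}^2=\iint_{[t_1,t_2]^2}H(t,t')\,dt'dt.
\]
The set of $t_1$ such that $t,t'\in[t_1,t_1+\tau]$ has measure $\tau-\min(\tau,|t-t'|)$. By Fubini's theorem,
\begin{equation}\label{ID2}
\|v(\cdot+\tau)-v\|_{L^2(\R;L^2)}^2
=\tau\|v(T)-v(0)\|_{L^2}^2-\iint\min(\tau,|t-t'|)H(t,t')\,dt'dt.
\end{equation}
This is \eqref{ID}. The first term on the right is at most $4\tau\|w\|_{L^\infty_TL^2}^2$. It remains to bound the double integral by $C\tau^{2b}\|F^\sharp\|_{L^2_TL^{p_b}}^2$.

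\smallskip\noi
$\bullet$ {\bf Case 1:} $0<b<\frac12$.
By \eqref{disp} and \eqref{exp},
\[
|H(t,t')|\le|t-t'|^{2b-2}\|F^\sharp(t')\|_{L^{p_b}}\|F^\sharp(t)\|_{L^{p_b}}.
\]
Since $\int_\R\min(\tau,|t|)|t|^{2b-2}dt=C_b\tau^{2b}$, the bound follows from Young's inequality.

\smallskip\noi
$\bullet$ {\bf Case 2:} $b=0$.
The assumption $p_0>1$ means that $\s>2$. The bound is Lemma \ref{LEM:bi} with $\nu=1$, $\eta=0$, and $\theta(t)=\min(\tau,|t|)$.
\end{proof}

The next lemma turns decay of $\Omega_w$ into space-time integrability. For an integer $n\ge0$, we define the part of $w$ with modulation $\les2^n$ by
\[
w_n(t)=S(t)v_n(t),\qquad v_n(t)=2^n\int_0^{2^{-n}}v(t+\tau)d\tau.
\]

\begin{lemma}\label{LEM:emb}
Let $M=\|w\|_{L^\infty_TL^2}$ and $\omega_n=\Omega_w(2^{-n})$. Then, for $n\ge0$ and $0\le b\le\frac12$,
\begin{align}
\|w-w_n\|_{L^2_TL^2}&\le\omega_n,\label{E1}\\
\|w-w_n\|_{L^2_TL^{q_b}}&\les\sum_{j\ge n}2^{jb}\omega_j,\label{E2}\\
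\|w_n\|_{L^2_TL^{q_b}}&\les M+\sum_{0\le j<n}2^{jb}\omega_j.\label{E3}
\end{align}
In particular, if $\omega_n=O(2^{-n\beta})$ for some $\beta>b$, then $w\in L^2_TL^{q_b}$.
\end{lemma}

\begin{proof}
Minkowski's inequality gives $\|v-v_n\|_{L^2(\R;L^2)}\le\omega_n$, and hence \eqref{E1}. Let $z=v_{j+1}-v_j$. Since $\dt v_j=2^j(v(\cdot+2^{-j})-v)$, we have
\[
\|z\|_{L^2(\R;L^2)}\le2\omega_j,\qquad \|\dt z\|_{L^2(\R;L^2)}\le3\cdot2^j\omega_j.
\]
On an interval $J$ of length $2^{-j}$, \eqref{Str} gives
\[
\|S(t)z\|_{L^2(J;L^{\bq})}\les\|z\|_{L^\infty(J;L^2)}+\|\dt z\|_{L^1(J;L^2)}
\les2^{\frac j2}\|z\|_{L^2(J;L^2)}+2^{-\frac j2}\|\dt z\|_{L^2(J;L^2)}.
\]
We square this and sum over a partition of $[0,1]$ to get $\|w_{j+1}-w_j\|_{L^2_TL^{\bq}}\les2^{j/2}\omega_j$. Since $\frac1{q_b}=\frac{1-2b}2+\frac{2b}{\bq}$, H\"older's inequality yields
\[
\|w_{j+1}-w_j\|_{L^2_TL^{q_b}}\les2^{jb}\omega_j.
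\]
Similarly, the bounds $\|v_0(t)\|_{L^2}\le M$ and $\|\dt v_0(t)\|_{L^2}\le2M$ give $\|w_0\|_{L^2_TL^{q_b}}\les M$. As $w_j\to w$ in $L^2_TL^2$, summation in $j$ proves \eqref{E2} and \eqref{E3}.
\end{proof}

\section{Linear equations with rough potentials}\label{SEC:3}

In this section, we consider a function $w\in L^\infty_TL^2$ such that
\begin{equation}\label{lin}
Lw=F,\qquad F\in L^2_TL^p+L^2_TL^2,\qquad |F|\le(A+V)|w|\quad\text{a.e.}
\end{equation}
Here $A\ge1$ is a constant and $V=V(x,t)\ge0$. No regularity of $V$ in $x$ or $t$ is assumed.

\subsection{Critical potentials}

\begin{theorem}\label{THM:lin}
Let $\s$ satisfy \eqref{sig}, and let $1<p\le2$ with $\frac1p\le\frac12+\frac1\s$. There exists $\eps_0=\eps_0(d,\s,p)>0$ with the following property. If $w\in L^\infty_TL^2$ satisfies \eqref{lin} and $\|V\|_{L^\infty_TL^\s}\le\eps_0$, then
\[
w\in C([0,T];L^2)\cap L^2_TL^{\bq}.
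\]
If, in addition, $w(0)=0$, then $w\equiv0$.
\end{theorem}

\begin{proof}
We may assume that $p=p_b$ for some $0\le b<\frac12$. This is automatic if $p<\bq'$. Otherwise, choose $b\in(0,\frac12)$ with $p_b>1$. Splitting a function $f(t)$ at the height $\|f(t)\|_{L^p}$ shows that $L^2_TL^p\subset L^2_TL^{p_b}+L^2_TL^2$.

Fix $b_1$ and $b_2$ such that
\[
\max\Big(b,\ \frac12-\frac{\s-1}{4\s-2}\Big)<b_1<b_2<\frac12.
\]
Set $W=\frac V{A+V}\frac Fw$ where $w\ne0$, and $W=0$ elsewhere. Then
\[
F=Ww+G,\qquad |W|\le V,\qquad |G|\le A|w|.
\]
By \eqref{exp} and H\"older's inequality, whenever $p_\beta\ge1$ we have
\begin{equation}\label{Hol}
\|Wz\|_{L^2_TL^{p_\beta}}\le\eps_0\|z\|_{L^2_TL^{q_\beta}}.
\end{equation}
Let $M$, $\omega_n$, and $w_n$ be as in Lemma \ref{LEM:emb}.

\smallskip\noi
{\bf Step 1:} \emph{We show that $\omega_n=O(2^{-nb_2})$.}

Proposition \ref{PROP:mod} and \eqref{lin} give the initial bound
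\begin{equation}\label{S1}
\sup_{n\ge0}2^{nb}\omega_n<\infty.
\end{equation}
To improve it, we apply Proposition \ref{PROP:mod} again, with $h=2^{-n}$ and
\[
F^\sharp=W(w-w_n),\qquad F^\flat=Ww_n+G.
\]
By \eqref{Hol} and \eqref{E3},
\[
\|F^\flat\|_{Y_T}\les AM+\eps_0\sum_{j<n}2^{\frac j2}\omega_j.
\]
If $b>0$, fix $\beta\in(0,b)$ with $p_\beta>1$. By \eqref{Hol} and \eqref{E2},
\[
\|F^\sharp\|_{L^2_TL^{p_\beta}}\les\eps_0\sum_{j\ge n}2^{j\beta}\omega_j,
\]
and this is finite by \eqref{S1}. If $b=0$, take $\beta=0$. Then \eqref{Hol} and \eqref{E1} give $\|F^\sharp\|_{L^2_TL^{p_0}}\le\eps_0\omega_n$. In both cases, Proposition \ref{PROP:mod} with $\beta$ in place of $b$ yields
\begin{equation}\label{S2}
\omega_n\les AM2^{-\frac n2}+\eps_0\sum_{j<n}2^{-\frac{n-j}2}\omega_j+\eps_0E_n,
\end{equation}
where $E_n=\sum_{j\ge n}2^{\beta(j-n)}\omega_j$ if $b>0$, and $E_n=\omega_n$ if $b=0$.

For $\Lambda\ge1$, let $\mu_n=\min(2^{nb_2},\Lambda2^{nb})$ and $X=\sup_n\mu_n\omega_n$. By \eqref{S1}, $X$ is finite. The weights satisfy
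\[
\frac{\mu_n}{\mu_j}\le2^{b_2(n-j)}\quad\text{for }j<n,\qquad
\frac{\mu_n}{\mu_j}\le2^{-b(j-n)}\quad\text{for }j\ge n.
\]
Multiply \eqref{S2} by $\mu_n$. The geometric series converge, because $b_2<\frac12$, and because $\beta<b$ when $b>0$. We obtain
\[
X\le CAM+C\eps_0X,
\]
where $C$ depends only on $d$, $\s$, and $p$. If $C\eps_0\le\frac12$, then $X\le2CAM$. Letting $\Lambda\to\infty$ proves the claim.

\smallskip\noi
{\bf Step 2:} \emph{We reach the endpoint space.}

By Step 1 and Lemma \ref{LEM:emb}, $w\in L^2_TL^{q_{b_1}}$. The Duhamel formula reads
\[
w=z_0+\mathcal Kw,\qquad\text{where }\ z_0=S(t)w(0)+\D G\ \text{ and }\ \mathcal Kz=\D(Wz).
\]
By \eqref{Str} and H\"older's inequality, $z_0$ belongs to both $L^2_TL^{q_{b_1}}$ and $L^2_TL^{\bq}$. By Corollary \ref{COR:FV} and \eqref{Hol}, $\mathcal K$ has norm at most $\frac12$ on each of these spaces if $\eps_0$ is small. Hence $w=\sum_{k\ge0}\mathcal K^kz_0$ in the first space, and the series also converges in the second. Thus $w\in L^2_TL^{\bq}$. It follows that $F\in Y_T$, and so $w\in C([0,T];L^2)$.

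Finally, apply \eqref{Str} on $[0,t]$ and absorb the term $C\eps_0\|w\|_{L^2([0,t];L^{\bq})}$ into the left-hand side. This gives
\[
\|w(t)\|_{L^2}\les\|w(0)\|_{L^2}+A\int_0^t\|w(t')\|_{L^2}dt'.
\]
The last assertion follows from Gronwall's inequality.
\end{proof}

\subsection{Subcritical potentials}
For a subcritical potential, no smallness is needed and $p=1$ is allowed.

\begin{corollary}\label{COR:lin}
Let $\max(1,\frac d2)<\kappa<\infty$, and let $1\le p\le2$ with $\frac1p\le\frac12+\frac1\kappa$. Let $w\in L^\infty_TL^2$ satisfy \eqref{lin} with $V\in L^\infty_TL^\kappa$. If $w(0)=0$, then $w\equiv0$.
\end{corollary}

\begin{proof}
Fix $\s$ with $\max(1,\frac d2)<\s<\kappa$.

\smallskip\noi
$\bullet$ {\bf Case 1:} $p>1$.
Replace $A$ by $A+R$ and $V$ by $V\ind_{V>R}$. Since
\[
\|V\ind_{V>R}\|_{L^\s}^\s\le R^{\s-\kappa}\|V\|_{L^\kappa}^\kappa,
\]
Theorem \ref{THM:lin} applies when $R$ is large.

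\smallskip\noi
$\bullet$ {\bf Case 2:} $p=1$.
Here $\s<\kappa\le2$. Let $b=1-\frac\s2\in(0,\frac12)$, so that $p_b=1$ and $q_b=\s'$. Proposition \ref{PROP:mod} gives $\Omega_w(h)=O(h^b)$. By Lemma \ref{LEM:emb}, $w\in L^2_TL^q$ for all $2\le q<\s'$. Choose $q$ with $\kappa'<q<\s'$. Then $V|w|\in L^2_TL^{\tilde p}$, where $\frac1{\tilde p}=\frac1\kappa+\frac1q\in(\frac12,1)$. Hence \eqref{lin} holds with $\tilde p$ in place of $p$, and Case 1 applies.
\end{proof}

\section{Unconditional uniqueness}\label{SEC:4}

\subsection{Uniqueness in Lebesgue spaces}

\begin{proof}[Proof of Theorem \ref{THM:3}]
Let $w=u_1-u_2$, $F=\N(u_1)-\N(u_2)$, and $U=|u_1|+|u_2|$. For $R\ge1$, \eqref{N1} gives $|F|\le(A+V)|w|$ with
\begin{equation}\label{AV}
A=1+C_0(1+R)^\al,\qquad V=C_0(2U)^\al\ind_{U>R}.
\end{equation}
Set $\kappa=\frac r\al>1$ and $p=\min(2,\frac r{\al+1})\ge1$. Then $V\in L^\infty_TL^\kappa$. Since $U^{(\al+1)p}\ind_{U>1}\le U^r$, we also have $V|w|\in L^\infty_TL^p$. Thus \eqref{lin} holds. Moreover, $r\ge2$ implies $\frac1p\le\frac12+\frac1\kappa$.

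In case (i), $\kappa>\frac d2$, and Corollary \ref{COR:lin} gives $w\equiv0$.

In case (ii), $\kappa=\frac d2$ and $p>1$. The set $\{U(t):0\le t\le T\}$ is compact in $L^r$, so $\|V\|_{L^\infty_TL^{d/2}}\to0$ as $R\to\infty$. Theorem \ref{THM:lin} with $\s=\frac d2$ gives $w\equiv0$.
\end{proof}

Under \eqref{range}, Sobolev's inequality gives $H^s\subset L^2\cap L^{r_*}$. If the inequality in \eqref{range} is strict, then also $H^s\subset L^r$ for some $r>r_*$. Hence Theorem \ref{THM:3} implies Theorem \ref{THM:1} except when $(d,\al,s)=(3,2,\frac12)$. We treat this case next.

\subsection{The doubly critical case in three dimensions}
In this subsection, $d=3$, $\al=2$, and $\s=\frac32$, so that $\bq=6$. We need a weighted form of \eqref{Str}.

\begin{lemma}\label{LEM:wt}
Let $z\in C([0,T];L^2)$ and $\gamma\in L^2([0,T])$. Suppose that $\|Lz\|_{Y(J)}\le\|\gamma\|_{L^2(J)}$ for every interval $J\subset[0,T]$. Then
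\[
\int_0^T\|z(t)\|_{L^2}^2\|z(t)\|_{L^6}^2dt\les\|z\|_{L^\infty_TL^2}^4+\int_0^T\|z(t)\|_{L^2}^2|\gamma(t)|^2dt.
\]
\end{lemma}

\begin{proof}
Let $\eta>0$ and $a(t)=\|z(t)\|_{L^2}+\eta$. By \eqref{Str}, there is a constant $C_1$ such that, on any interval $J=[t,t']$,
\[
|a(t')-a(t)|\le C_1\|\gamma\|_{L^2(J)},\qquad
\|z\|_{L^2(J;L^6)}\le C_1\big(a(t)+\|\gamma\|_{L^2(J)}\big).
\]
Set $t_0=0$. Given $t_k<T$, let $t_{k+1}$ be the first time at which $C_1\|\gamma\|_{L^2([t_k,t_{k+1}])}=\frac12a(t_k)$. If there is no such time, set $t_{k+1}=T$. Since $a\ge\eta$, we reach $T$ in finitely many steps.

On $J_k=[t_k,t_{k+1}]$ we have $a\sim a(t_k)$, and hence $\int_{J_k}a^2\|z\|_{L^6}^2dt\les a(t_k)^4$. On every interval except possibly the last, $a(t_k)^4\sim\int_{J_k}a^2|\gamma|^2dt$. We sum in $k$ and let $\eta\to0$.
\end{proof}

\begin{proposition}\label{PROP:3d}
Every solution $u\in C([0,T];H^{\frac12}(\R^3))$ to \eqref{NLS} belongs to $L^2_TL^6$.
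\end{proposition}

\begin{proof}
Let $u=\sum_{K}u_K$ be a smooth Littlewood-Paley decomposition over dyadic $K\ge1$, with partial sums $u_{\le N}$ and tails $u_{>N}$. Set
\[
c_K(t)=K^{\frac12}\|u_K(t)\|_{L^2},\qquad e_K(t)=K^{-\frac12}\|u_K(t)\|_{L^6}.
\]
Bernstein's inequality gives $e_K\les c_K$. Let $0<\eps<1$. By compactness of the orbit in $H^{1/2}$, there is $N_0$ such that
\begin{equation}\label{C1}
\sum_{K>N_0}c_K(t)^2\le\eps^2\qquad\text{for all }t\in[0,T].
\end{equation}
Let $N>N_0$ and $u_{\rm mid}=u_{\le N}-u_{\le N_0}$. Below, $C$ and the implicit constants are independent of $\eps$, $N_0$, and $N$. The constants $B$ may depend on $u$ and $N_0$, but not on $N$.

Since $|\N(u)|\les|u|+|u|^3$, we can write $\N(u)=F_1+F_2+F_3$ with
\[
|F_1|\les|u|+|u_{\le N_0}|^3,\qquad |F_2|\les|u_{\rm mid}|^3,\qquad |F_3|\les|u_{>N}|^3.
\]
In particular, $\|F_1\|_{L^2_TL^2}\le B$. Define the bounded function
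\[
g(t)=N^{-\frac12}\|F_1(t)\|_{L^2}+N^{-\frac12}\|F_2(t)\|_{L^{6/5}}+\|F_3(t)\|_{L^1}.
\]
By Bernstein's inequality, for $K\ge N$ and any interval $J\subset[0,T]$,
\begin{equation}\label{C2}
\|Lu_K\|_{Y(J)}+\|Lu_{\le K}\|_{Y(J)}\les K^{\frac12}\|g\|_{L^2(J)}.
\end{equation}
Hence \eqref{Str} gives
\begin{equation}\label{C3}
\|u_{\le N}\|_{L^2_TL^6}\le B+CN^{\frac12}\|g\|_{L^2}.
\end{equation}
By H\"older's and Sobolev's inequalities and \eqref{C1},
\[
\|F_2\|_{L^{6/5}}\les\|u_{\rm mid}\|_{L^3}^2\|u_{\rm mid}\|_{L^6}\les\eps^2\|u_{\rm mid}\|_{L^6}.
\]
Together with \eqref{C3}, this gives
\begin{equation}\label{C4}
N^{-\frac12}\|F_2\|_{L^2_TL^{6/5}}\le BN^{-\frac12}+C\eps^2\|g\|_{L^2}.
\end{equation}

We turn to $F_3$. For $\frac13\le\vartheta\le1$ and $\frac1q=\frac12-\frac\vartheta3$, we have
\[
\|u_K\|_{L^q}\le K^{\vartheta-\frac12}c_K^{1-\vartheta}e_K^\vartheta\les K^{\vartheta-\frac12}(c_K^2e_K)^{\frac13}.
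\]
We use this with $\vartheta=\frac23,\frac12,\frac13$, for which the three values of $\frac1q$ add up to one. By H\"older's inequality and the arithmetic-geometric mean inequality,
\[
\|u_{>N}\|_{L^3}^3\les\sum_{N<K_1\le K_2\le K_3}\Big(\frac{K_1}{K_3}\Big)^{\frac16}\prod_{j=1}^3(c_{K_j}^2e_{K_j})^{\frac13}
\les\sum_{K>N}c_K^2e_K.
\]
The Cauchy-Schwarz inequality and \eqref{C1} then give $\|F_3\|_{L^1}^2\les\eps^2\sum_{K>N}c_K^2e_K^2$. On the other hand, Lemma \ref{LEM:wt} and \eqref{C2} show that, for $K>N$,
\[
\int_0^Tc_K^2e_K^2\,dt\les K^{-2}+\int_0^Tc_K^2g^2\,dt.
\]
Summing in $K$ and using \eqref{C1} once more, we obtain
\begin{equation}\label{C5}
\|F_3\|_{L^2_TL^1}\les N^{-1}+\eps^2\|g\|_{L^2}.
\end{equation}

By \eqref{C4} and \eqref{C5}, $\|g\|_{L^2}\le BN^{-1/2}+C\eps^2\|g\|_{L^2}$. We fix $\eps$ with $C\eps^2\le\frac12$. Then \eqref{C3} bounds $\|u_{\le N}\|_{L^2_TL^6}$ uniformly in $N$, and the proposition follows.
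\end{proof}

Now let $u_1,u_2\in C([0,T];H^{1/2}(\R^3))$ be solutions with the same data, and let $V$ be as in \eqref{AV}. For large $R$, $V$ is small in $L^\infty_TL^{3/2}$. By Proposition \ref{PROP:3d}, $V|u_1-u_2|\in L^2_TL^{6/5}$. Theorem \ref{THM:lin} with $p=\frac65$ gives $u_1=u_2$. This finishes the proof of Theorem \ref{THM:1}.

\subsection{Weak solutions to the mass-critical NLS}
Let $\N(u)=\pm|u|^{4/d}u$. We call a solution on a compact interval $J$ a \emph{Strichartz solution} if it belongs to $C(J;L^2)\cap L^{2(d+2)/d}(\R^d\times J)$. We use two known facts.
\begin{itemize}
\item[(a)] (Cazenave-Weissler \cite{CW}; see also \cite{Caz}.) Strichartz solutions conserve mass, and two of them that agree at one time are equal. Data of small $L^2$-norm give global Strichartz solutions.
\item[(b)] (Dodson \cite{D1,D2}.) Let $d\ge3$ and $u_0\in L^2$. In the focusing case, assume that $\|u_0\|_{L^2}<\|Q\|_{L^2}$. Then there is a solution in $C(\R;L^2)\cap L^{2(d+2)/d}(\R^d\times\R)$ with data $u_0$, and it scatters.
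\end{itemize}

\begin{proof}[Proof of Theorem \ref{THM:4}]
Let $\s=\frac d2$ and $p=\frac{2d}{d+4}$. Then $p>1$ and $\N(u)\in L^\infty_TL^p$. Let $\eps_0$ be as in Theorem \ref{THM:lin}, and fix $\eta>0$ with $(4\eta)^{4/d}\le\eps_0$. Call a time $t_0$ \emph{regular} if $u$ is a Strichartz solution on a neighborhood of $t_0$ in $[0,T]$.

We claim that $t_0$ is regular if
\begin{equation}\label{M1}
\limsup_{t\to t_0}\|u(t)-u(t_0)\|_{L^2}<\eta.
\end{equation}
Choose $R\ge1$ with $\|(|u(t_0)|-R)_+\|_{L^2}\le\eta$. We have the pointwise bound
\[
|u(t)|\ind_{|u(t)|>2R}\le2|u(t)-u(t_0)|+2(|u(t_0)|-R)_+.
\]
Hence $V=|u|^{4/d}\ind_{|u|>2R}$ satisfies $\|V(t)\|_{L^{d/2}}\le\eps_0$ for $t$ in a compact neighborhood $J$ of $t_0$. Theorem \ref{THM:lin}, applied on $J$ with $w=u$, gives $u\in C(J;L^2)\cap L^2(J;L^{2d/(d-2)})$. The claim follows by H\"older's inequality.

Let $\Sigma$ be the closed set of times that are not regular. Suppose that $\Sigma$ is not empty, and write $\mathcal M(t)=\|u(t)\|_{L^2}^2$. Let $I$ be a connected component of $[0,T]\setminus\Sigma$. By (a) and (b), $u$ agrees on $I$ with a global Strichartz solution. By weak continuity, the two also agree on the closure $\bar I$, so $\mathcal M$ is constant on $\bar I$. Since $\bar I$ meets $\Sigma$, we conclude that
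\[
\sup_{[0,T]}\mathcal M=\sup_\Sigma\mathcal M<\infty.
\]
Choose $t_0\in\Sigma$ with $\mathcal M(t_0)>\sup_{[0,T]}\mathcal M-\eta^2$. By weak continuity,
\[
\limsup_{t\to t_0}\|u(t)-u(t_0)\|_{L^2}^2=\limsup_{t\to t_0}\mathcal M(t)-\mathcal M(t_0)<\eta^2.
\]
Thus \eqref{M1} holds and $t_0$ is regular, which is a contradiction.

Therefore $u$ is a Strichartz solution on $[0,T]$. The remaining assertions follow from (a) and (b).
\end{proof}

\subsection{The exceptional case}

\begin{proof}[Proof of Theorem \ref{THM:2}]
We construct a positive radial function $\phi\in L^2(\R^4)\setminus L^3(\R^4)$, of arbitrarily small $L^2$-norm, such that
\begin{equation}\label{X1}
\Delta\phi-\phi+\phi^2=0\qquad\text{in the sense of distributions on }\R^4.
\end{equation}
Then $e^{it}\phi$ is a solution in $C(\R;L^2)$ with constant mass. By (a), there is also a global Strichartz solution with data $\phi$. It lies in $L^3(\R^4\times[0,T])$ for every $T$, whereas $e^{it}\phi$ does not. This proves the theorem.

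Write $\rho=|x|$ and let $\Gamma(\rho)=\rho^{-1}K_1(\rho)$, where $K_1$ is the modified Bessel function. Then $\Gamma>0$, and $\Delta\Gamma=\Gamma$ away from the origin. Moreover,
\[
\Gamma\sim\rho^{-2}\ \text{ and }\ |\Gamma'|\les\rho^{-3}\quad\text{for }\rho\le1,
\qquad \Gamma\sim\rho^{-\frac32}e^{-\rho}\quad\text{for }\rho\ge1.
\]
For $\phi=\Gamma z$ and $\rho>0$, equation \eqref{X1} becomes $(\rho^3\Gamma^2z')'=-\rho^3\Gamma^3z^2$. We solve it in the form
\begin{equation}\label{X2}
z'(\rho)=\frac1{\rho^3\Gamma(\rho)^2}\int_\rho^\infty y^3\Gamma(y)^3z(y)^2dy,\qquad z(\infty)=\eps.
\end{equation}
On $[1,\infty)$, the right-hand side is $O(\rho^{-3/2}e^{-\rho}\|z\|_{L^\infty}^2)$. For small $\eps>0$, the contraction principle therefore gives a solution there with $z=\eps+O(\eps^2)$ and $0<\rho z'\les\eps^2$. We continue it to smaller $\rho$ as a solution of the second order equation. The identity \eqref{X2} persists.

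Let $(\rho_0,\infty)$, with $0\le\rho_0<1$, be the maximal interval on which $z$ exists, $z>0$, and $\rho z'<\frac12z$. On this interval $z$ is increasing, $z\le\eps$, and
\[
z(\rho)^2\le z(y)^2\le\frac y\rho\,z(\rho)^2\qquad\text{for }y\ge\rho.
\]
For $\rho\le1$ we have $\rho^3\Gamma^2\sim\rho^{-1}$, $\int_\rho^\infty y^3\Gamma^3dy\sim\rho^{-2}$, and $\int_\rho^\infty y^4\Gamma^3dy\sim\rho^{-1}$. Inserting these bounds in \eqref{X2} and integrating, we find
\begin{equation}\label{X3}
\rho z'\sim z^2\qquad\text{and}\qquad z(\rho)\sim\frac1{\eps^{-1}+\log\frac1\rho}
\qquad\text{for }\rho_0<\rho\le1.
\end{equation}
In particular, $\rho z'\le C\eps z\le\frac14z$ there. If $\rho_0$ were positive, \eqref{X3} would allow us to continue $z$ past $\rho_0$ with the same properties. Hence $\rho_0=0$.

By \eqref{X3},
\[
\|\phi\|_{L^2}^2\les\eps^2+\int_0^1\Big(\eps^{-1}+\log\frac1\rho\Big)^{-2}\frac{d\rho}\rho\les\eps,
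\]
while $\phi\notin L^3$. Finally, $\rho^3(\phi+|\phi'|)\les z(\rho)\to0$ as $\rho\to0$, and $\phi^2\in L^1$. Green's formula on $\{|x|>\rho\}$, with $\rho\to0$, shows that \eqref{X1} holds across the origin.
\end{proof}

\smallskip\noi
{\bf Concluding remark:}
Theorems \ref{THM:1} and \ref{THM:2} determine exactly which triples $(d,\al,s)$ in the range \eqref{range} give unconditional uniqueness for the class \eqref{N1}. The answer is the same for the focusing power. For the defocusing power, one case is not decided here, namely $\N(u)=|u|u$ in $C([0,T];L^2(\R^4))$. By Theorem \ref{THM:2}, a proof of uniqueness in that case would have to use the sign of the nonlinearity.

\end{document}
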